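\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\xx}{\langle x\rangle}

\title[Monge--Amp\`ere Equations with Homogeneous Right-Hand Side]{Degenerate/Singular Monge--Amp\`ere Equations with Homogeneous Right-Hand Side in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study strictly convex solutions of the equation
$$\det D^2u=|x|^\alpha\qquad(\alpha>-n)$$
near the origin of $\R^n$, $n\ge3$. In the plane, Daskalopoulos and Savin proved that solutions are $C^{2,\delta}$ for $\alpha>0$ and asymptotically radial for $\alpha<0$. We show that for every $\alpha>0$ solutions are $C^{1,1}$ and twice differentiable at the origin. The same holds for a class of right-hand sides which contains all smooth nonnegative functions with nondegenerate zeros. For small $\alpha>0$ solutions are $C^{2,\delta}$. However, the planar theorem fails in general: for $n\ge4$ and all large $\alpha$ there are solutions which are not $C^2$, and this already happens for $\det D^2u=|x|^{26}$ in $\R^4$. For $-n<\alpha<0$ we prove that all solutions are asymptotically radial.
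\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the behavior at the origin of convex solutions of the degenerate/singular Monge--Amp\`ere equation
\begin{equation}\label{eq:main}
\det D^2u=|x|^\alpha\quad\text{in }B_1\subset\R^n,
\end{equation}
where $\alpha>-n$. In view of Pogorelov's singular examples, we consider strictly convex solutions. They are smooth away from the origin by \cite{Caf90b}.

For $n=2$, Daskalopoulos and Savin \cite{DS09} proved that $u\in C^{2,\delta}$ if $\alpha>0$, and that $u$ is asymptotic to the radial solution if $\alpha<0$. Their regularity proof approximates \eqref{eq:main} in thin sections by $\det D^2v=|x_1|^\alpha$, which becomes linear after a partial Legendre transform. This device is special to the plane, and to our knowledge no counterpart of their results was known for $n\ge3$.

We show that the singular case extends to all dimensions, while the degenerate case changes in nature. For all $\alpha>0$ solutions are $C^{1,1}$, and they are $C^{2,\delta}$ when $\alpha$ is small. For $n\ge4$ and large $\alpha$, the $C^{1,1}$-regularity is optimal: the Hessian exists at every point but can be discontinuous, even if the right-hand side is a polynomial with a single zero.

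These results are related to several lines of earlier work.
\begin{enumerate}
\item The planar equation: The motivation in \cite{DS09} was the Weyl problem with nonnegative curvature. For that problem, Li and Su \cite{LS26} recently obtained $C^{2,1}$ embeddings when the zeros of the curvature are nondegenerate. Jiang and Shi \cite{JS26} found a smooth metric with no $C^2$ embedding, whose curvature vanishes to infinite order along a curve through its only zero. In our example the order of vanishing is finite and the same in all directions.
\item Degenerate equations in higher dimensions: Guan, Trudinger, and Wang \cite{GTW99} proved global $C^{1,1}$ estimates for $\det D^2u=f$ when $f^{1/(n-1)}\in C^{1,1}$; see \cite{Blo03} for interior estimates. The exponent is sharp by examples of Wang \cite{Wan95}. For $f=|x|^\alpha$ the condition means $\alpha\ge2(n-1)$, and $f^{1/(n-1)}$ is not even Lipschitz if $\alpha<n-1$. For certain smooth $f\approx|x|^{2m}$, Rios, Sawyer, and Wheeden \cite{RSW08} proved that a solution is smooth if it is assumed to be $C^2$ with a Hessian of rank at least $n-1$.
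\item Fractional order expansions: The linearization at a solution with one degenerate direction is $\Delta_{x'}+x_n^{-\alpha}D_{nn}$. Expansions for this operator are used in \cite{DS09} and by Le and Savin \cite{LS17}. Kim, Lee, and Yun \cite{KLY23} developed them to all orders, for parabolic equations with variable coefficients, by means of an intrinsic distance $s$. Our starting point is the corresponding expansion with two degenerate directions, in which new exponents appear.
\item Monotonicity formulas: To obtain homogeneous blow-ups we use the monotonicity formula found by Collins and Tong \cite{CT25} for optimal transport maps. A formula for $\det D^2v=v^q$ is used by Jin, Mooney, Sen, Tu, and Xiong \cite{JMSTX26}. Homogeneous solutions of \eqref{eq:main} correspond to self-similar solutions of flows by powers of the Gauss curvature, which were studied by Andrews \cite{And03} and by Brendle, Choi, and Daskalopoulos \cite{BCD17}.
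\end{enumerate}

Let us explain heuristically why $C^2$-regularity fails. Write $x=(x',z)\in\R^2\times\R^{n-2}$, and let $(r,\omega)$ be polar coordinates for $x'$. If $D^2u(0)$ is the projection onto the $z$-variables, then small sections are much longer in $x'$ than in $z$. In such sections \eqref{eq:main} is close to $\det D^2v=r^\alpha$, which is solved by
$$v_0=c_0r^\beta+\tfrac12|z|^2,\qquad\beta=2+\alpha/2.$$
In terms of $z$ and $s\approx r^{\beta/2}$, the function $v_0$ has degree $2$. Its linearized equation has the solutions
$$\varphi=z_1z_2\,s^\nu\cos j\omega,$$
where $\nu=\nu(j,\alpha)>0$ is small if $\alpha$ is large. Seen from the origin, $\varphi$ has degree $2+\nu$ and is negligible. Seen from the point $t$ of the $z_1$-axis, it looks like $tz_2s^\nu\cos j\omega$. This has degree $1+\nu<2$, and becomes comparable to $v_0$ at the scale $s\approx t^{1/(1-\nu)}$. The right-hand side detects that we have left the origin only at the scale $s\approx t^{\beta/2}$. If the first scale is larger, then $D^2u$ cannot stay close to $D^2u(0)$. With one degenerate direction the only term of this kind is bilinear, and it is removed by a shear.

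The rest of the paper is arranged in the following way. Section~\ref{sec:pre} contains the notation, the main theorems, and the known results that we use. In Section~\ref{sec:c11} we prove $C^{1,1}$-regularity, and $C^{2,\delta}$-regularity for small $\alpha$. Section~\ref{sec:hom} treats blow-ups and the singular case. The solution which is not $C^2$ is constructed in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:pre}
\subsection{Notations}
The following conventions are used throughout.
\begin{enumerate}
\item Solutions: A solution of $\det D^2u=f$ is a convex Aleksandrov solution on a convex open set $\Omega$, and $d\mu=f\,dx$. Unless boundary values are prescribed, we subtract a supporting affine function, so that $u(0)=0$ and $u\ge0$. The Legendre transform of $u$ is $u^*$.
\item Sections: We write $S_h(y)=\{x:u(x)<u(y)+Du(y)\cdot(x-y)+h\}$ and $S_h=\{u<h\}$.
\item Linearized operator: We put $L_u=u^{ab}D_{ab}$, where $(u^{ab})=(D^2u)^{-1}$. Since the cofactor matrix is divergence free, $L_u$ is symmetric with respect to $\mu$.
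\item Radial solution: We put $p=2+\alpha/n$ and $u_0=p^{-1}(p-1)^{-1/n}|x|^p$. Then $u_0$ solves \eqref{eq:main}.
\item Admissible densities: For $\alpha>0$, we call $f$ admissible if $\Lambda^{-1}|l|^\alpha\le f\le\Lambda|l|^\alpha$ for some vector-valued affine function $l\not\equiv0$. This notion is affine invariant.
\item Constants: The letters $c,C$ denote positive constants, and $a\approx b$ means $ca\le b\le Ca$.
\end{enumerate}

\subsection{Main Results}
The first theorem does not require exact homogeneity.

\begin{theorem}\label{thm:c11}
Let $n\ge3$, $\alpha>0$, and assume that $f\in C^2(B_1\setminus\{0\})$ satisfies
\begin{equation}\label{eq:f}
f\ge\Lambda^{-1}|x|^\alpha\qquad\text{and}\qquad|D^kf|\le\Lambda|x|^{\alpha-k}\quad(k=0,1,2).
\end{equation}
Suppose $u$ is a strictly convex solution of $\det D^2u=f$ in $B_1$. Then $u\in C^{1,1}_{\rm loc}(B_1)$. Moreover, there is a symmetric matrix $Q$ such that
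$$u(x)=\tfrac12Qx\cdot x+o(|x|^2)\qquad\text{and}\qquad D^2u(x)\le Q+o(1)I\qquad\text{as }x\to0.$$
\end{theorem}

By Taylor's formula, \eqref{eq:f} holds near the origin for every smooth $f\approx|x|^{2m}$. In particular, if $f\ge0$ is smooth and $D^2f>0$ at each zero of $f$, then strictly convex solutions are locally $C^{1,1}$ in every dimension $n\ge3$.

\begin{theorem}\label{thm:small}
For each $n\ge3$ there is $\alpha_0(n)>0$ with the following property. If $0<\alpha\le\alpha_0$, then every strictly convex solution of \eqref{eq:main} is in $C^{2,\delta}_{\rm loc}(B_1)$ for some $\delta=\delta(n,\alpha)>0$.
\end{theorem}

\begin{theorem}\label{thm:ex}
Let $n\ge4$, $\alpha\ge n$, and assume that some integer $j\ge3$ satisfies
\begin{equation}\label{eq:j}
1+\frac\alpha4<j^2<\frac{3\alpha^2}{8(\alpha+2)}.
\end{equation}
Then \eqref{eq:main} has a strictly convex solution whose Hessian is discontinuous at the origin.
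\end{theorem}

Condition \eqref{eq:j} holds if $\frac83j^2+2\le\alpha<4j^2-4$. For $j=3$ this is the interval $[26,32)$, and the intervals with $j\ge6$ cover $[98,\infty)$.

\begin{theorem}\label{thm:hom}
Let $n\ge3$, and suppose $u$ is a strictly convex solution of \eqref{eq:main}.
\begin{enumerate}
\item If $-n<\alpha<0$, then $u(x)/u_0(x)\to1$ as $x\to0$.
\item If $\alpha>0$, there are two possibilities. Either $u\approx|x|^p$ near the origin and every subsequential limit of $r^{-p}u(rx)$ as $r\to0$ is homogeneous of degree $p$, or
$$r^{-p}\min_{|x|=r}u\to0\qquad\text{and}\qquad r^{-p}\max_{|x|=r}u\to\infty\qquad\text{as }r\to0.$$
\end{enumerate}
\end{theorem}

\begin{remark}
The constant $\alpha_0$ is obtained by compactness. We do not know whether all solutions are $C^2$ for the pairs $(n,\alpha)$, $\alpha>0$, which are covered by neither Theorem~\ref{thm:small} nor Theorem~\ref{thm:ex}. In particular we do not decide this for $\alpha=2$, or for $n=3$ and large $\alpha$.
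\end{remark}

\subsection{Sections and the Linearized Equation}
We use freely the comparison principle, the solvability and stability of the Dirichlet problem, and the interior estimates of Pogorelov and Caffarelli; see \cite{Fig17,Gut16}.

If $S$ is a bounded convex set and $l$ is affine, then the subset of $S$ where $|l|\le t\sup_S|l|$ lies in a slab and has measure at most $C(n)t|S|$. Hence an admissible density satisfies
\begin{equation}\label{eq:Ainf}
\mu(S)\approx|S|\sup_Sf\qquad\text{and}\qquad c\Big(\frac{|E|}{|S|}\Big)^{1+\alpha}\le\frac{\mu(E)}{\mu(S)}\le C\frac{|E|}{|S|}\quad(E\subset S).
\end{equation}
Thus the results of \cite{Caf91} and \cite{CG97} apply. In the next two lemmas, $n\ge2$ and the constants depend only on $n$, $\Lambda$, and an upper bound for $\alpha$.

\begin{lemma}[\cite{Caf91}, {\cite[Chapter 3]{Gut16}}]\label{lem:sec}
Let $\det D^2u=f$ with $f$ admissible, and let $S=S_h(y)\Subset\Omega$. Then $u$ is strictly convex and $C^1$ in $S$, and the following statements hold.
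\begin{enumerate}
\item $|S|^2\sup_Sf\approx|S|\,\mu(S)\approx h^n$.
\item There is an ellipsoid $E$ centered at the origin with $E\subset S-y\subset CE$.
\item If $S_{2h}(y)\Subset\Omega$ and $x\in S$, then $S\subset S_{Kh}(x)$ for a constant $K$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:CG}
In Lemma~\ref{lem:sec}, assume also that $u$ is smooth and $f>0$. Put $S'=S_{h/2}(y)$.
\begin{enumerate}
\item If $L_uw=g$ in $S$ and $w=0$ on $\partial S$, then $|w|\le C|S|^{1/n}\|g\|_{L^n(S,\mu)}$.
\item If $w\ge0$ and $L_uw\le0$ in $S$, then $\mu(S'\cap\{w>t\inf_{S'}w\})\le Ct^{-c}\mu(S')$ for $t\ge1$.
\item If $w\ge0$ and $L_uw=0$ in $S$, then $\sup_{S'}w\le C\inf_{S'}w$. Consequently, if $E=B_1$, then solutions of $L_uw=0$ with $|w|\le1$ in $S$ are uniformly H\"older continuous in $S'$.
\end{enumerate}
\end{lemma}

Here (1) is the Aleksandrov--Bakelman--Pucci estimate after an affine change of variables. Statements (2) and (3) are the weak Harnack and Harnack inequalities of Caffarelli and Guti\'errez \cite{CG97}.

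\subsection{Approximation of Solutions}\label{sec:app}
Let $u$ and $f$ be as in Theorem~\ref{thm:c11}, and put $\xx=(|x|^2+\eps^2)^{1/2}$. We interpolate between $\eps^\alpha$ and $f$ by a cutoff function at scale $\eps$, and then mollify at a much smaller scale. This gives smooth functions $f_\eps$ which satisfy \eqref{eq:f} with $\xx$ in place of $|x|$ and a constant independent of $\eps$. They are admissible, and they converge to $f$ locally uniformly, and in $C^2_{\rm loc}$ away from the origin. If $f=|x|^\alpha$, we simply take $f_\eps=\xx^\alpha$.

Fix $h_0\in(0,1)$ with $S_{4h_0}\Subset B_1$. Solve $\det D^2u^\eps=f_\eps$ in $S_{4h_0}$ with the boundary values of $u$, and subtract the tangent plane at the origin. Then $u^\eps$ is smooth, and $u^\eps\to u$ in $C^1_{\rm loc}(S_{4h_0})$ and in $C^2_{\rm loc}(S_{4h_0}\setminus\{0\})$.

Let $S$ be a compactly contained section of $u^\eps$ of height $h$, and let $R=\sup_S\xx$. Since $S\subset B_R$, Lemma~\ref{lem:sec} gives
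\begin{equation}\label{eq:vol}
|S|^2R^\alpha\approx h^n,\qquad\mu(S)\approx h^{n/2}R^{\alpha/2},\qquad h/R^2\le Ch^{\frac\alpha{2n+\alpha}}.
\end{equation}

\section{$C^{1,1}$-Regularity and $C^{2,\delta}$-Regularity}\label{sec:c11}
This section is devoted to Theorems~\ref{thm:c11} and~\ref{thm:small}. All constants are independent of $\eps$.

\subsection{$C^{1,1}$-Regularity}
Second derivatives of $u^\eps$ are subsolutions of the linearized equation up to an error $\xx^{-2}$. The main point is that the potential of this error is sublinear in the $C^{1,1}$ norm.

\begin{lemma}\label{lem:barrier}
Let $h_k=2^{-k}h_0$, $S^k=\{u^\eps<h_k\}$, $L=L_{u^\eps}$, and $M=1+\sup_{S^0}|D^2u^\eps|$. Let $\Phi_i$ solve
$$L\Phi_i=-\xx^{-2}\quad\text{in }S^i,\qquad\Phi_i=0\quad\text{on }\partial S^i.$$
Then $0\le\Phi_i\le CM^{1-\tau}h_i^\tau$ for some $\tau=\tau(n,\alpha)\in(0,1)$.
\end{lemma}

\begin{proof}
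Put $g_k=\xx^{-2}\mathbf 1_{S^k\setminus S^{k+1}}$ and $J_k=|S^k|^{1/n}\|g_k\|_{L^n(\mu)}$. Let $a=\min\{\alpha,1\}$, $R=\sup_{S^k}\xx$, and $\rho=(h_k/M)^{1/2}$. Since $B_\rho\subset S^{k+1}$, we have $g_k^nf_\eps\le CR^{\alpha-a}\rho^{a-2n}$. By \eqref{eq:vol},
$$J_k^n\le C|S^k|^2R^{\alpha-a}\rho^{a-2n}\le CM^{n-a/2}(h_k/R^2)^{a/2}.$$
Therefore
\begin{equation}\label{eq:J}
J_k\le CM^{1-\tau}h_k^\tau,\qquad\tau=\frac{a\alpha}{2n(2n+\alpha)}.
\end{equation}

For $l\le k$, let $\phi_{l,k}\ge0$ solve $L\phi_{l,k}=-g_k$ in $S^l$ with zero boundary values. Since $\Phi_i=\sum_{k\ge i}\phi_{i,k}$, it suffices by \eqref{eq:J} to prove that $\phi_{i,k}\le CJ_k$. For $i\in\{k-1,k\}$ this is Lemma~\ref{lem:CG}(1).

Let $i<l\le k-1$. We use $Lu^\eps=n$, the symmetry of $L$, H\"older's inequality, and Lemma~\ref{lem:sec}(1) to get
$$n\int_{S^{l-1}}\phi_{l-1,k}\,d\mu=\int(h_{l-1}-u^\eps)g_k\,d\mu\le C\frac{h_l}{h_k}\mu(S^k)J_k.$$
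The function $\phi_{l-1,k}-\phi_{l,k}$ is a nonnegative solution of $Lw=0$ in $S^l$, and $S^k\subset S^{l+1}$. The Harnack inequality and \eqref{eq:vol} give
$$\sup_{S^k}(\phi_{l-1,k}-\phi_{l,k})\le C\frac{h_l\,\mu(S^k)}{h_k\,\mu(S^{l+1})}J_k\le C\Big(\frac{h_k}{h_l}\Big)^{\frac n2-1}J_k.$$
Since $n\ge3$, summing over $l$ shows that $\phi_{i,k}\le CJ_k$ in $S^k$. The maximum principle extends this bound to $S^i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:c11}]
Let $e$ be a unit vector. By the concavity of $\log\det$,
$$Lu^\eps_{ee}\ge(\log f_\eps)_{ee}\ge-C_1\xx^{-2}.$$
Thus $u^\eps_{ee}-C_1\Phi_i$ is a subsolution in $S^i$. On $\partial S^0$ the Hessian of $u^\eps$ is bounded uniformly in $\eps$. Hence Lemma~\ref{lem:barrier} gives $M\le C+CM^{1-\tau}$, and so $M\le C$. Letting $\eps\to0$, we obtain $u\in C^{1,1}_{\rm loc}$.

Next, let $m_i=\sup_{S_{h_i}\setminus\{0\}}u_{ee}$, and let $q(e)$ be the limit of this nonincreasing sequence. For fixed $i$ and small $\eps$, the function
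$$w=m_i+h_i+C_1\Phi_i-u^\eps_{ee}$$
is a supersolution in $S^i$. It is nonnegative on $\partial S^i$, hence in $S^i$, and
$$\inf_{S^{i+1}}w\le\xi_i:=m_i-q(e)+Ch_i^\tau.$$
We apply Lemma~\ref{lem:CG}(2) and let $\eps\to0$. For large $i$ this gives
$$\mu\big(S_{h_{i+1}}\cap\{u_{ee}<q(e)-\xi_i^{1/2}\}\big)\le C\xi_i^{c/2}\mu(S_{h_{i+1}}).$$
Since $\xi_i\to0$ and $0\le u_{ee}\le m_i$ in $S_{h_i}$, it follows from \eqref{eq:Ainf} that
\begin{equation}\label{eq:mean}
\frac1{|S_h|}\int_{S_h}|u_{ee}-q(e)|\,dx\to0\quad\text{as }h\to0.
\end{equation}
In particular the averages of $D^2u$ over $S_h$ converge to a matrix $Q$, and $q(e)=Qe\cdot e$. As $D^2u$ is bounded, the definition of $q$ gives $D^2u(x)\le Q+o(1)I$.

Finally, choose matrices $A_h$ with $A_hB_1\subset S_h\subset A_hB_C$. Put $v_h=u(A_h\,\cdot)/h$ and $P_h=\sqrt hA_h^{-1}$. The matrices $P_h$ are bounded because $u\le C|x|^2$. Every sequence $h\to0$ has a subsequence along which $P_h\to P$ and $v_h\to v$ locally uniformly in $B_1$. For $y\in\R^n$, \eqref{eq:mean} shows that the second derivative of $v$ along the vector $Py$ equals $Qy\cdot y$ in the sense of distributions. Since $v$ is continuous and $v\ge0=v(0)$, we get for $|y|\le c$ that
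$$h^{-1}u(\sqrt hy)=v_h(P_hy)\to v(Py)=\tfrac12Qy\cdot y.$$
The convergence is uniform and the limit does not depend on the subsequence. This is the required expansion.
\end{proof}

\subsection{$C^{2,\delta}$-Regularity for small $\alpha$}
We first compare the linearized equation with the one for $\alpha=0$.

\begin{lemma}[Approximation Lemma]\label{lem:approx}
There are $\theta,\alpha_0\in(0,1)$, depending only on $n$, with the following property. Let $0<\alpha\le\alpha_0$, let $u$ be a smooth solution of $\det D^2u=\xx^\alpha$, and let $S_h(y)\Subset\Omega$. Then
$$\theta^{2/3}(S_h(y)-y)\subset S_{\theta h}(y)-y.$$
If $L_uH=0$ and $|H|\le1$ in $S_h(y)$, then $|H-l|\le\theta^{3/4}$ in $S_{\theta h}(y)$ for some affine function $l$.
\end{lemma}

\begin{proof}
Consider a sequence of such pairs $u_i,H_i$ with $\alpha_i\to0$. After an affine normalization, $y=0$, $h=1$, and $B_1\subset S_1\subset B_C$. The right-hand sides become $f_i=c_i|l_i|^{\alpha_i}$, where $\sup_{S_1}|l_i|=1$ and $c_i\approx1$. Along a subsequence $c_i\to c_\infty$, $f_i\to c_\infty$ almost everywhere, and $u_i\to v$ with $\det D^2v=c_\infty$. In $\{v<1/2\}$ the function $v$ is uniformly convex and smooth, with bounds depending only on $n$. By Lemma~\ref{lem:CG}(3), we may assume that $H_i\to H$ locally uniformly there.

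We claim that $L_vH=0$. Let $\phi$ be smooth with $L_v\phi>0$ on a closed ball in $\{v<1/2\}$. Fix a small $t>0$. For large $i$ we have $\det D^2(v+t\phi)>c_i\ge f_i$ on the ball. By the arithmetic-geometric mean inequality, $L_{u_i}(v+t\phi)>n=L_{u_i}u_i$. Thus $\phi+(v-u_i)/t$ are strict subsolutions for $L_{u_i}$ which converge uniformly to $\phi$. Therefore $\phi\pm H$ has no strict interior maximum. This means that $H$ is a viscosity solution, and hence a smooth one.

For fixed small $\theta$ and large $i$, we now have $B_{c\sqrt\theta}\subset\{u_i<\theta\}\subset B_{C\sqrt\theta}$. On this set, $H_i$ differs from the tangent plane of $H$ at $0$ by at most $C\theta$. Since $c,C$ depend only on $n$, both conclusions hold for a suitable $\theta(n)$ and large $i$. The lemma follows by contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
It suffices to estimate $u=u^\eps$ near the origin uniformly in $\eps$. We already know that $|D^2u|\le C$ in $S^0$. Let $y$ be near the origin and $h$ small, so that $S=S_h(y)\Subset S^0$. Let $\rho(h)=\operatorname{dist}(y,\partial S)$, so that $\rho(h)\ge c\sqrt h$. Put
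$$E(h)=\rho(h)^{-1}\min_{l}\sup_S|Du-l|,$$
where $l$ ranges over affine maps, and let $A_h(y)$ be the linear part of a minimizer.

We have $L_u(Du)=D\log f_\eps$. Since $\int_S|x|^{\alpha-n}dx\le C|S|^{\alpha/n}$ and $|S|\ge c\rho^n$, \eqref{eq:vol} gives
$$\rho^{-n}|S|\int_S|D\log f_\eps|^nd\mu\le C\rho^{-n}|S|^2\rho^{\alpha-n}\le C\Big(\frac h{\rho^2}\Big)^{n-\frac\alpha2}\Big(\frac h{R^2}\Big)^{\frac\alpha2}\le Ch^{n\tau}.$$
By Lemma~\ref{lem:CG}(1), $Du-l$ is within $C\rho h^\tau$ of a solution of the homogeneous equation in $S$. We apply Lemma~\ref{lem:approx} to each component, using the maximum norm for vectors, and obtain
$$E(\theta h)\le\theta^{1/12}E(h)+Ch^\tau.$$
Hence $E(h)\le Ch^{\delta/2}$ for some $\delta>0$. It follows that $|A_h(y)-A_{\theta h}(y)|\le Ch^{\delta/2}$. Since $u$ is smooth, $A_h(y)\to D^2u(y)$, and therefore
$$|A_h(y)-D^2u(y)|\le Ch^{\delta/2}.$$
Given a nearby point $y'$, take $h=C|y-y'|^2$ with $y'\in S_h(y)$. By Lemma~\ref{lem:sec}(3),
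$$S_h(y)\subset S_{Kh}(y')\subset S_{K^2h}(y)\subset y+K^2(S_h(y)-y).$$
By Lemma~\ref{lem:sec}(2), the values of $\rho$ for the first two sections are comparable. Comparing the two affine maps on $S_h(y)$ gives $|A_h(y)-A_{Kh}(y')|\le Ch^{\delta/2}$. Thus $|D^2u(y)-D^2u(y')|\le C|y-y'|^\delta$.
\end{proof}

\section{Asymptotic behavior of solutions}\label{sec:hom}
Here we prove Theorem~\ref{thm:hom}, together with a planar Liouville theorem needed in Section~\ref{sec:ex}. Let $n\ge2$ and $\alpha>-n$, and let $u$ be a strictly convex solution of $\det D^2u=|x|^\alpha$. Put $\psi=x\cdot Du$ and $\kappa=(n+\alpha)/p$. By convexity,
\begin{equation}\label{eq:psi}
u(x)\le\psi(x)\le u(2x).
\end{equation}
Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$. When $S_t\Subset\Omega$, define
$$\Theta_u(t)=t^{-\kappa}\int\chi(\psi/t)\,d\mu.$$
The rescaled solutions $u_r=r^{-p}u(r\,\cdot)$ satisfy $\Theta_{u_r}(t)=\Theta_u(r^pt)$. The next lemma is a form of the monotonicity formula of Collins and Tong \cite{CT25}. We include its short proof.

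\begin{lemma}\label{lem:mono}
Let $w=\psi-pu$. Then
$$\Theta_u'(t)=p^{-2}t^{-\kappa-2}\int\chi'(\psi/t)\,u^{ab}w_aw_b\,d\mu\le0.$$
\end{lemma}

\begin{proof}
Write $\zeta(\psi)=\chi(\psi/t)$. Integrating the divergence of $\zeta(\psi)|x|^\alpha x$, we get
$$\int\big[(n+\alpha)\zeta+(\psi+u_{ab}x_ax_b)\zeta'\big]d\mu=0.$$
In the variable $y=Du$ we have $\psi=y\cdot Du^*(y)$ and $d\mu=dy$. As a function of $y$, $\zeta(\psi)$ is smooth and compactly supported, since it equals $1$ near the null set $\partial u(0)$. Integrating the divergence of $\zeta(\psi)y$, we get
$$\int\big[n\zeta+(\psi+u^{ab}u_au_b)\zeta'\big]d\mu=0.$$
We add $(p-1)^2$ times the second identity to the first. Since $n+\alpha=n(p-1)$ and
$$u^{ab}w_aw_b=u_{ab}x_ax_b-2(p-1)\psi+(p-1)^2u^{ab}u_au_b,$$
we find $p^2\int(\kappa\zeta+\psi\zeta')\,d\mu=-\int\zeta'u^{ab}w_aw_b\,d\mu$. This is the stated formula.
\end{proof}

\begin{lemma}\label{lem:hom}
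Suppose that $u_{r_i}\to v$ locally uniformly in $\R^n$, and that $\Theta_u(r_i^pt)$ converges to a finite limit independent of $t>0$. Then $v$ is homogeneous of degree $p$.
\end{lemma}

\begin{proof}
Let $F$ be a compact subset of $\{v>0\}$, and let $\psi_i,w_i$ correspond to $u_{r_i}$. By \eqref{eq:psi}, the functions $\psi_i$ are bounded between positive constants on $F$. Integrating Lemma~\ref{lem:mono} over a large interval of $t$ gives $\int_Fu_{r_i}^{ab}(w_i)_a(w_i)_b\,dx\to0$. The integrals $\int_F\Delta u_{r_i}\,dx$ are bounded, so $\int_F|Dw_i|\,dx\to0$ by the Cauchy--Schwarz inequality. Hence $x\cdot Dv-pv$ is locally constant in $\{v>0\}$.

Since $\det D^2v=|x|^\alpha$, the convex set $\{v=0\}$ has no interior, and it lies in a hyperplane through the origin. On each side of this hyperplane $x\cdot Dv-pv$ is constant, and it tends to $0$ at the origin. Thus it vanishes.
\end{proof}

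For $\alpha\le-1$ the measure $\mu$ is not doubling on convex sets, so a limit could a priori vanish on a ray. We exclude this by a reflection argument, modeled on the treatment of the entropy point by Guan and Ni \cite{GN17}.

\begin{lemma}\label{lem:pos}
Let $v\ge0$ be a solution of $\det D^2v=|x|^\alpha$ in $\R^n$ which is homogeneous of degree $p$. Then $g=v^{1/p}$ is positive and smooth on $\mathbb S^{n-1}$, $\nabla^2g+gI>0$, and
\begin{equation}\label{eq:sphere}
p^n(p-1)\,g^{n+1+\alpha}\det(\nabla^2g+gI)=1.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the convex cone $Z=\{v=0\}$ is not $\{0\}$. Since $p>1$, the closure of $\{v^*<\infty\}$ is the polar cone $Z^\circ$. It has positive measure, so the convex hull of $Z\cap\mathbb S^{n-1}$ does not contain $0$. The direction of its point nearest to $0$ is a unit vector $e\in Z$ with $e\cdot x>0$ on $Z\setminus\{0\}$. Thus $-e$ is interior to $Z^\circ$.

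The convex set $F=\{v^*\le1\}$ is compact. Let $[y,y+te]$, $t>0$, be a maximal segment in $F$. Then $y$ is interior to $Z^\circ$, where $v^*$ is continuous, and so $v^*(y)=1$. Therefore the integral of $D_ev^*$ over this segment is nonpositive, and that of $|D_ev^*|$ is at most $2$. The map $Dv^*$ pushes Lebesgue measure on $Z^\circ$ forward to $\mu$, and $v^*=(p-1)v(Dv^*)$ by homogeneity. With $S=\{(p-1)v\le1\}$, we obtain
$$\int_Sx\cdot e\,d\mu=\int_FD_ev^*\,dy\le0,$$
and both integrals converge absolutely.

On the other hand, $S+te\subset S$ for $t>0$. Hence the reflection of $S\cap\{x\cdot e<0\}$ across $e^\perp$ is contained in $S$. Since $\mu$ is invariant under this reflection, the last inequality forces $S$ to be symmetric. Then $-e\in Z$, which is a contradiction.

Thus $v\approx|x|^p$, and the contact set of every supporting plane is compact. If such a set is not a point, it has an extreme point other than $0$, contrary to \cite{Caf90a}. So $v$ is strictly convex, and smooth away from $0$. The remaining assertions follow from $D^2v=pg^{p-1}D^2g+p(p-1)g^{p-2}Dg\otimes Dg$.
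\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
(1) For small $t=r^p$, let $\Gamma=\{u<l\}$ be a centered section \cite{Caf96}. This means that $l$ is affine, $l(0)=t$, and $\Gamma$ has its center of mass at $0$. Since $-\Gamma/n\subset\Gamma$ and $l\ge0$ on $\Gamma$, we have $\Gamma\subset S_{(n+1)t}\Subset B_1$. The polar body satisfies $|\Gamma^\circ|\approx|\Gamma|^{-1}$.

Comparison with a cone gives $\mu(\Gamma)\ge t^n|\Gamma^\circ|$. If $\psi(x)<t$, then for $\tilde x\in\Gamma$,
$$Du(x)\cdot\tilde x\le u(\tilde x)+\psi(x)\le(n+2)t.$$
Thus $Du(x)\in(n+2)t\,\Gamma^\circ$. By Lemma~\ref{lem:mono}, $\Theta_u(t)\ge c$ for small $t$. Consequently,
\begin{equation}\label{eq:chain}
cr^{n+\alpha}\le t^\kappa\Theta_u(t)\le Ct^n/|\Gamma|\le C\mu(\Gamma).
\end{equation}
So $\tilde\Gamma=\Gamma/r$ satisfies $|\tilde\Gamma|\le C$ and $\mu(\tilde\Gamma)\ge c$. Since $\alpha<0$, we have $\mu(\tilde\Gamma\setminus B_R)\le CR^\alpha\le c/2$ for a fixed large $R$. As $|x|^\alpha$ is locally integrable, $|\tilde\Gamma\cap B_R|$ is bounded below. Being convex and centered, $\tilde\Gamma$ contains a fixed ball about $0$.

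It follows that $u\le C|x|^p$, and by \eqref{eq:chain} that $\Theta_u(0+)<\infty$. Hence the family $u_r$ is precompact. By Lemmas~\ref{lem:hom} and~\ref{lem:pos}, each limit is $g^p$, where $g$ solves \eqref{eq:sphere}. Thus $g$ is the support function of a smooth, closed, strictly convex hypersurface in $\R^n$, and it is a constant multiple of the Gauss curvature raised to the power $1/(n+1+\alpha)$. The theorem of \cite{BCD17} states that such a hypersurface is a sphere whenever this power exceeds $1/(n+1)$. Therefore $g$ is constant, and $u_r\to u_0$.

(2) Let $R_t=\sup_{S_t}|x|$. By \eqref{eq:psi} and Lemma~\ref{lem:sec}(1),
$$\Theta_u(t)\approx t^{-\kappa}\mu(S_t)\approx(R_t/t^{1/p})^{\alpha/2}\approx t^{n/p}/|S_t|.$$
If $\Theta_u(0+)<\infty$, then $R_t\le Ct^{1/p}$ and $|S_t|\ge ct^{n/p}$. Then Lemma~\ref{lem:sec}(2) gives $u\approx|x|^p$, and Lemma~\ref{lem:hom} applies. Otherwise $R_t/t^{1/p}\to\infty$ and $|S_t|/t^{n/p}\to0$. Taking $t=\min_{|x|=r}u$ in the first limit and $t=\max_{|x|=r}u$ in the second, we get the other possibility.
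\end{proof}

\begin{lemma}\label{lem:planar}
Let $n=2$, $\alpha>0$, and let $j$ be a positive integer with $4j^2>\alpha+4$. Suppose $u\approx|x|^p$ solves $\det D^2u=|x|^\alpha$ in $\R^2$ and is invariant under the rotation by $\pi/j$. Then $u=u_0$.
\end{lemma}

\begin{proof}
Assume first that $u$ is homogeneous. This case is contained in \cite{And03}, but there is a short direct proof. By \eqref{eq:sphere}, $g''+g=cg^{-q}$ with $q=3+\alpha$. Write $g=w^\lambda$ with $\lambda=\frac{3+q}{3(1+q)}$, and put $k=1-\lambda(1+q)$. Then
$$\lambda\big(w''+(\lambda-1)w'^2/w\big)+w=cw^k.$$
We multiply by $w''+kw'^2/w$ and integrate over the circle. The right-hand side contributes zero. Using $\int w''w'^2/w=\frac13\int w'^4/w^2$, we obtain
$$\int w''^2+\frac{q(q-3)}{9(1+q)}\int\frac{w'^4}{w^2}=(\alpha+4)\int w'^2.$$
Since $w$ has period $\pi/j$, we have $\int w''^2\ge4j^2\int w'^2$. Thus $w$ is constant.

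In general, $u$ is strictly convex by Lemma~\ref{lem:sec}, and $\Theta_u$ is bounded and monotone. By Lemma~\ref{lem:hom} and the first case, $u_r\to u_0$ both as $r\to0$ and as $r\to\infty$. Hence $\Theta_u(0+)=\Theta_{u_0}=\Theta_u(\infty)$, and $\Theta_u$ is constant. Lemma~\ref{lem:hom} with $r_i=1$ shows that $u$ is homogeneous.
\end{proof}

\section{Failure of $C^2$-Regularity}\label{sec:ex}
We now prove Theorem~\ref{thm:ex}, whose hypotheses are assumed throughout this section. As in the introduction, $x=(x',z)\in\R^2\times\R^{n-2}$, and $(r,\omega)$ are polar coordinates for $x'$. Put
$$\beta=2+\frac\alpha2,\qquad\sigma=1-\frac2\beta,\qquad v_0=\frac{r^\beta}{\beta\sqrt{\beta-1}}+\frac{|z|^2}2,\qquad s=\frac2\beta(\beta-1)^{1/4}r^{\beta/2}.$$
Then $\det D^2v_0=r^\alpha$, and a direct computation gives
$$L_0:=L_{v_0}=D_{ss}+\frac{1+2\sigma}sD_s+\frac{1-\sigma^2}{s^2}D_{\omega\omega}+\Delta_z.$$
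We write $\|x\|=(s^2+|z|^2)^{1/2}$, $\cB_\rho=\{\|x\|<\rho\}$, and $T_\rho x=(\rho^{2/\beta}x',\rho z)$. The sets $\cB_\rho=T_\rho\cB_1$ are strictly convex.

Define $\nu>0$ by $\nu(\nu+2\sigma)=(1-\sigma^2)j^2$. Then $L_0$ annihilates $s^\nu\cos j\omega$ and
$$\varphi=z_1z_2s^\nu\cos j\omega.$$
The two inequalities in \eqref{eq:j} are equivalent to
\begin{equation}\label{eq:nu}
4(1+\sigma)<(1-\sigma^2)(2j)^2\qquad\text{and}\qquad\nu<\sigma.
\end{equation}

Let $G_1$ be the group generated by the maps
$$\omega\mapsto-\omega\qquad\text{and}\qquad(\omega,z_2)\mapsto(\omega+\pi/j,-z_2),$$
where the other variables are unchanged. It fixes the $z_1$-axis and contains the rotation of $x'$ by $2\pi/j$. Let $G$ be generated by $G_1$, the exchange of $z_1$ and $z_2$, and the sign changes of $z_k$ for $k\ge3$. Both $v_0$ and $\varphi$ are $G$-invariant. We call an $\R^{n-2}$-valued function equivariant if it transforms under $G$ like the $z$-gradient of an invariant function.

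\subsection{Fractional order expansion for the model operator}
The function $s^{-2\sigma}$ is a positive solution of $L_0H=0$ which blows up on $\{s=0\}$. Hence this set can be ignored when the maximum principle is applied to bounded functions.

\begin{lemma}\label{lem:exp}
Let $L_0H=0$ and $|H|\le1$ in $\cB_1\setminus\{s=0\}$. Then $|D_z^kH|\le C_k$ in $\cB_{3/4}\setminus\{s=0\}$. If $H$ is even and $2\pi/j$-periodic in $\omega$, then in $\cB_{1/4}\setminus\{s=0\}$,
\begin{equation}\label{eq:exp}
\big|H-a_0-a_1\cdot z-(b_0+b_1\cdot z)s^\nu\cos j\omega\big|\le C\|x\|^2
\end{equation}
with coefficients bounded by $C$. If $H$ is vector-valued and equivariant, then
\begin{equation}\label{eq:exp2}
|H-Az-aD_z\varphi|\le C\|x\|^2
\end{equation}
for some matrix $A$ and number $a$.
\end{lemma}

\begin{proof}
Fix a point of $\cB_{1-2\rho}$ with coordinates $(s_0,\omega_0,z_0)$, and put $t=(z-z_0)\cdot e$ for a unit vector $e$. In the set $\{s<s_0+\rho,\ |z-z_0|<\rho,\ t>0\}$, the function
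$$\rho^{-2}\big[(s-s_0)_+^2+|z-z_0|^2+Ct(\rho-t)\big]$$
is a supersolution for large $C$. It dominates the absolute value of the odd part of $H$ in $t$ on the boundary, and hence inside. This gives $|D_zH|\le C/\rho$ at the chosen point. Since $D_z$ commutes with $L_0$, the higher bounds follow by iteration.

Now fix $|z|\le1/4$, and regard $\Delta_zH$ as a bounded right-hand side for $s\le1/2$. Write
$$H=H_0(s,z)+H_1(s,z)\cos j\omega+H_2,$$
where $H_2$ contains the frequencies $2j,3j,\dots$. The ordinary differential equations for the bounded functions $H_0$ and $H_1$ give
$$H_0=a(z)+O(s^2)\qquad\text{and}\qquad H_1=b(z)s^\nu+O(s^2).$$
The norm $N(s)$ of $H_2$ in $L^2(d\omega)$ satisfies, where it is positive,
$$N''+\frac{1+2\sigma}sN'-\frac{(1-\sigma^2)(2j)^2}{s^2}N\ge-C.$$
By \eqref{eq:nu}, a large multiple of $s^2$ is a barrier, so $N\le Cs^2$. Interior estimates on dyadic annuli then give $|H_2|\le Cs^2$. The same argument applies to the $z$-derivatives of $H$, so $a$ and $b$ are bounded in $C^2$. Taylor's formula yields \eqref{eq:exp}.

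In the equivariant case, the four terms of the expansion have distinct degrees, so each is equivariant. As $G$ fixes no nonzero vector, $a_0=0$. Let $I_k$ denote the sign change of $z_k$. For $k=1,2$ we have $I_kb_0=-b_0$ and $I_kb_1I_k=-b_1$. Thus $b_0=0$, and only the $(1,2)$ and $(2,1)$ entries of the matrix $b_1$ can be nonzero. They are equal by the exchange symmetry. This proves \eqref{eq:exp2}.
\end{proof}

\subsection{Compactness}
The rescalings of our solution will satisfy equations of the form
\begin{equation}\label{eq:vi}
\det D^2v_i=(r^2+|B_iz+b_i|^2)^{\alpha/2},\qquad B_i\to0,\quad b_i\to0,
\end{equation}
with matrices $B_i$ and vectors $b_i$. These densities are admissible with $\Lambda=1$.

\begin{lemma}\label{lem:compact}
Let $v_i$ satisfy \eqref{eq:vi} and converge to $v_0$ locally uniformly in $\cB_R$. Suppose that $H_i=a_i\cdot D_zv_i+l_i$ are uniformly bounded in $\cB_R$, where $l_i$ is affine and $B_ia_i\to0$. Then a subsequence of $H_i$ converges locally uniformly in $\cB_R$ to a function $H$, and $L_0H=0$ for $s>0$.
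\end{lemma}

\begin{proof}
Since $v_0$ is strictly convex, near any point of $\cB_R$ we can work in compactly contained sections of $v_i$ of fixed height. In such a section let $\tilde v$ have the boundary values of $v_i$ and solve
$$\det D^2\tilde v=\tilde f:=(r^2+|B_iz+b_i|^2+\delta^2)^{\alpha/2}.$$
Then $\tilde v$ is smooth, and $\tilde v\to v_i$ in $C^1_{\rm loc}$ as $\delta\to0$. The function $\tilde H=a_i\cdot D_z\tilde v+l_i$ satisfies $L_{\tilde v}\tilde H=a_i\cdot D_z\log\tilde f$. Since $\alpha\ge n$,
$$|a_i\cdot D_z\log\tilde f|^n\tilde f\le C|B_ia_i|^n.$$
By Lemma~\ref{lem:CG}(1), in a smaller section $\tilde H$ is within $C|B_ia_i|$ of a solution of the homogeneous equation. We apply Lemma~\ref{lem:CG}(3) and let $\delta\to0$. This gives, locally,
$$|H_i(x)-H_i(y)|\le C|x-y|^c+C|B_ia_i|.$$
Hence a subsequence converges. Locally in $\{s>0\}$, $v_i\to v_0$ smoothly and $L_{v_i}H_i\to0$ uniformly. Therefore $L_0H=0$ there.
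\end{proof}

\begin{lemma}\label{lem:model}
Let $v_i$ be $G_1$-invariant solutions of \eqref{eq:vi} on domains exhausting $\R^n$, with $v_i\ge0=v_i(0)$. Assume that each section $\{v_i<h\}$ is compactly contained in the domain for large $i$, and that
\begin{equation}\label{eq:split}
D_zv_i(x',z)-D_zv_i(x',0)\to z\quad\text{locally uniformly.}
\end{equation}
Then $v_i\to v_0$ in $C^1_{\rm loc}(\R^n)$.
\end{lemma}

\begin{proof}
The ellipsoid of Lemma~\ref{lem:sec}(2) for $\{v_i<h\}$ can be chosen invariant under the rotation of $x'$ by $2\pi/j$, where $j\ge3$. Also, $v_i(0,z)\to|z|^2/2$. So for large $i$ this section is comparable to $\{r<R\}\times\{|z|<\sqrt h\}$ for some $R$. Lemma~\ref{lem:sec}(1) gives $R^4(R+o(1))^\alpha\approx h^2$, that is, $R\approx h^{1/\beta}$. Hence the sequence is precompact, and each limit $v$ satisfies $v\approx v_0$ and $\det D^2v=r^\alpha$.

By \eqref{eq:split}, $v=\phi(x')+b(x')\cdot z+|z|^2/2$. This is convex in $x'$ for all $z\in\R^{n-2}$, so $b$ is affine. By rotation invariance $b$ is constant, and $b=0$ because $v\ge0=v(0)$. Now $\phi\approx r^\beta$ solves $\det D^2\phi=r^\alpha$ in $\R^2$ and is invariant under the rotation by $\pi/j$. By \eqref{eq:j} and Lemma~\ref{lem:planar}, $v=v_0$. The gradients converge by convexity.
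\end{proof}

\subsection{Construction of the solution}
We first perturb $v_0$ in the direction $\varphi$.

\begin{lemma}\label{lem:start}
Let $\delta>0$. For small $\eps>0$ there are $\eta\in(0,\eps^2]$ and a $G$-invariant solution $u^\eps$ of
$$\det D^2u^\eps=(r^2+\eta^2|z|^2)^{\alpha/2}\quad\text{in }\cB_2$$
such that $u^\eps\to v_0$ locally uniformly as $\eps\to0$, and
$$\big|\eps^{-1}(D_zu^\eps-z)-D_z\varphi\big|\le\delta\quad\text{in }\cB_1.$$
\end{lemma}

\begin{proof}
Multiplying $\varphi$ by a cutoff function of $s$, we get a smooth invariant function $\tilde\varphi$ which vanishes near $\{s=0\}$ and satisfies $|\tilde\varphi-\varphi|\le\delta'$ in $\cB_2$. The small number $\delta'$ is chosen below. Let $v^\eps$ solve
$$\det D^2v^\eps=r^\alpha\quad\text{in }\cB_2,\qquad v^\eps=v_0+\eps\tilde\varphi\quad\text{on }\partial\cB_2.$$
It is invariant by uniqueness.

Put $\phi_\pm=\tilde\varphi\pm A(4-\|x\|^2)$. Since $L_0\|x\|^2$ is a positive constant, $\pm L_0\phi_\pm\le-1$ for large $A$. Moreover $-CD^2v_0\le D^2\phi_\pm\le CD^2v_0$. So for small $\eps$ the functions $v_0+\eps\phi_\pm$ are convex, with Hessian determinant $r^\alpha(1+\eps L_0\phi_\pm+O(\eps^2))$. By comparison, $q^\eps=(v^\eps-v_0)/\eps$ satisfies $\phi_-\le q^\eps\le\phi_+$.

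For a vector $e$ in the $z$-space, $v_0+\eps q^\eps(\cdot+e)$ differs from $v^\eps(\cdot+e)$ by an affine function, so it solves the same equation as $v^\eps$. The barriers give $|q^\eps(x+e)-q^\eps(x)|\le C|e|$ on the boundary of $\cB_2\cap(\cB_2-e)$. By comparison this holds inside, and thus $|D_zq^\eps|\le C$.

Locally in $\cB_2\setminus\{s=0\}$ we have $v^\eps\to v_0$ smoothly, and $q^\eps$ solves a linear equation whose coefficients converge to those of $L_0$. Hence $q^\eps$ converges there in $C^2_{\rm loc}$ to the unique bounded solution $q$ of $L_0q=0$ with boundary values $\tilde\varphi$. The maximum principle gives $|q-\varphi|\le\delta'$. By Lemma~\ref{lem:exp}, $|D_zq-D_z\varphi|\le\delta/2$ in $\cB_1\setminus\{s=0\}$ if $\delta'$ is small.

Finally, let $u^\eps$ solve the equation of the lemma with the boundary values of $v^\eps$. By Lemma~\ref{lem:sec}, both functions are strictly convex and $C^1$ near $\overline{\cB_{3/2}}$ for small $\eps$ and $\eta$. Choose $\eta\in(0,\eps^2]$ so small that $|Du^\eps-Dv^\eps|\le\eps^2$ there. Then Lemma~\ref{lem:compact} applies to the components of $\eps^{-1}(D_zu^\eps-z)$ in $\cB_{3/2}$. It shows that their convergence to $D_zq$ is uniform in $\cB_1$.
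\end{proof}

The rest of the proof propagates the leading term of an expansion from scale to scale, in the spirit of Simon's three-annulus argument \cite{Sim83}. Fix $d\in(\nu,\sigma)$. Let $C_0$ be large compared to the constants in Lemma~\ref{lem:exp}, and fix $\theta\in(0,1/4)$ such that
$$\theta^d\ge3C_0\theta\qquad\text{and}\qquad3\theta^d<\theta^\nu<\tfrac13\theta^{\nu/2}.$$
We use the following observation twice. If $A\ge0$ and $|e(\rho)-A\rho^\nu|\le C_0\rho$ for $\rho\le\theta$, then
\begin{equation}\label{eq:cone}
e(\theta)\ge\theta^d\quad\Longrightarrow\quad\theta^d<\frac{e(\theta^2)}{e(\theta)}<\theta^{\nu/2}.
\end{equation}
Indeed, $A\theta^\nu\ge2C_0\theta$, and hence $\frac12A\rho^\nu\le e(\rho)\le\frac32A\rho^\nu$ for $\rho\le\theta$.

\begin{lemma}\label{lem:origin}
There are an invertible matrix $B$ and a strictly convex $G$-invariant solution $u$ of
\begin{equation}\label{eq:B}
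\det D^2u=(r^2+|Bz|^2)^{\alpha/2}
\end{equation}
near the origin with the following properties. The function $N(\rho)=\sup_{\cB_\rho}|D_zu-z|$ is positive, and
\begin{equation}\label{eq:N}
c(\rho/\rho')^{1+d}\le N(\rho)/N(\rho')\le C(\rho/\rho')^{1+\nu/2}\quad\text{for small }\rho\le\rho'.
\end{equation}
Every sequence $t\to0$ has a subsequence along which, for some $a\ne0$,
\begin{equation}\label{eq:blow}
N(t)^{-1}(D_zu-z)\circ T_t\to aD_z\varphi\quad\text{locally uniformly in }\R^n.
\end{equation}
\end{lemma}

\begin{proof}
For a vector-valued function $H$, put
$$E_H(\rho)=\rho^{-1}\min_Q\sup_{\cB_\rho}|H-Qz|,$$
where $Q$ ranges over matrices. If $H$ is equivariant, then by averaging we can choose a minimizer which commutes with the action of $G$ on $z$. Such a matrix is diagonal. By homogeneity, $E_{D_z\varphi}(\rho)=c_*\rho^\nu$ with $c_*>0$.

Let $u=u^\eps-u^\eps(0)$ be given by Lemma~\ref{lem:start}. By symmetry $Du(0)=0$. Write $E=E_{D_zu}$, and let $Q_k$ be the minimizer for $\rho=\theta^k$. We claim that for suitable small $\delta$ and $\eps$,
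\begin{equation}\label{eq:ind}
\theta^dE(\theta^{k-1})\le E(\theta^k)\le\theta^{\nu/2}E(\theta^{k-1})\quad\text{for all }k\ge1.
\end{equation}
Fix $\delta$ so small that $E(1)\approx\eps$ and \eqref{eq:ind} holds for $k=1$, for all small $\eps$. Note that
\begin{equation}\label{eq:Q}
|Q_0-I|\le C\eps\qquad\text{and}\qquad|Q_{k+1}-Q_k|\le CE(\theta^k).
\end{equation}

Suppose the claim fails for a sequence $\eps_i\to0$, for the first time at $k=k_i+1\ge2$. Put $\rho_i=\theta^{k_i-1}$ and $v_i=\rho_i^{-2}u\circ T_{\rho_i}$. Then $v_i$ satisfies \eqref{eq:vi} with $B_i=\eta_i\rho_i^\sigma I$ and $b_i=0$. By \eqref{eq:Q} and the upper bounds in \eqref{eq:ind} for $k\le k_i$,
$$|D_zv_i-z|\le C\eps_i(1+\|x\|)\quad\text{in }\cB_{1/\rho_i}.$$
Therefore $v_i\to v_0$ along a subsequence. This follows from Lemma~\ref{lem:model} if $\rho_i\to0$, and from $u^\eps\to v_0$ otherwise.

The lower bounds in \eqref{eq:ind} give $E(\rho_i)\ge c\eps_i\rho_i^d$, so $|B_i|/E(\rho_i)\le C\eps_i$. By Lemma~\ref{lem:compact}, a subsequence of $(D_zv_i-Q_{k_i-1}z)/E(\rho_i)$ converges in $\cB_1$ to an equivariant solution $H$ with $|H|\le1$ and $E_H(\theta)\ge\theta^d$. By \eqref{eq:exp2},
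$$\big|E_H(\rho)-c_*|a|\rho^\nu\big|\le C_0\rho.$$
Now \eqref{eq:cone} shows that \eqref{eq:ind} holds at $k_i+1$ for large $i$. This contradiction proves the claim.

Fix a small $\eps$ for which \eqref{eq:ind} holds. By \eqref{eq:Q}, the matrices $Q_k$ converge to a positive diagonal matrix $Q$ commuting with $G$, and $|Q_k-Q|\le CE(\theta^k)$. Thus
$$\sup_{\cB_{\theta^k}}|D_zu-Qz|\approx\theta^kE(\theta^k).$$
We replace $u$ by $u(\lambda x',Q^{-1/2}z)$, where $\lambda^{4+\alpha}=\det Q$. The new function is $G$-invariant and solves \eqref{eq:B} with $B=\eta\lambda^{-1}Q^{-1/2}$. It satisfies \eqref{eq:N} by \eqref{eq:ind}.

By \eqref{eq:N}, $N(t)=o(t)$ and $t^{1+\sigma}=o(N(t))$. Hence $t^{-2}u\circ T_t\to v_0$ by Lemma~\ref{lem:model}, and Lemma~\ref{lem:compact} applies to the functions in \eqref{eq:blow} in every $\cB_R$. Each limit $H$ is an equivariant solution in $\R^n\setminus\{s=0\}$ with
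$$\sup_{\cB_1}|H|=1\qquad\text{and}\qquad|H|\le C(\|x\|^{1+\nu/2}+\|x\|^{1+d}).$$
We apply \eqref{eq:exp2} in $\cB_R$. The coefficients do not depend on $R$, and the error is at most $CR^{d-1}\|x\|^2$. Letting $R\to\infty$ gives $H=Az+aD_z\varphi$. The decay at the origin forces $A=0$, and so $a\neq0$.
\end{proof}

\subsection{Discontinuity of the Hessian}
It remains to examine this solution from nearby points of the $z_1$-axis.

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Let $u$ be given by Lemma~\ref{lem:origin}. A linear change of variables and multiplication by a constant turn it into a strictly convex solution of \eqref{eq:main}. Suppose that its Hessian is continuous at the origin. Since $N(\rho)=o(\rho)$, we then have
\begin{equation}\label{eq:cont}
D_z^2u(x)\to I\quad\text{as }x\to0.
\end{equation}

Fix $\gamma$ with $\frac1{1-d}<\gamma<\frac1{1-\sigma}$. Let $X_t$ be the point with $x'=0$ and $z=te_1$. For $t^\gamma\le\rho\le t$, consider the $G_1$-invariant functions
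$$v_{t,\rho}(x)=\rho^{-2}\big[u(X_t+T_\rho x)-u(X_t)-Du(X_t)\cdot T_\rho x\big].$$
They satisfy
$$\det D^2v_{t,\rho}=\big(r^2+|\rho^\sigma Bz+t\rho^{\sigma-1}Be_1|^2\big)^{\alpha/2},$$
and $t\rho^{\sigma-1}\le t^{1-\gamma(1-\sigma)}\to0$. Condition \eqref{eq:split} follows from \eqref{eq:cont}. Therefore Lemma~\ref{lem:model} gives
\begin{equation}\label{eq:vt}
v_{t,\rho}\to v_0\quad\text{in }C^1_{\rm loc}\text{ as }t\to0,\text{ uniformly for }t^\gamma\le\rho\le t.
\end{equation}

Put $w=u_{z_2}-z_2$ and $N_t(\rho)=\sup_{X_t+\cB_\rho}|w|$. The function $w$ is even in $\omega$ and odd under the second generator of $G_1$. In particular $w(X_t)=0$, and \eqref{eq:vt} implies
\begin{equation}\label{eq:upper}
N_t(\rho)=o(\rho)\quad\text{as }t\to0,\text{ uniformly for }t^\gamma\le\rho\le t.
\end{equation}

We now prove a lower bound. Since $\varphi_{z_2}=z_1s^\nu\cos j\omega$, \eqref{eq:N} and \eqref{eq:blow} give, for small $t$,
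$$N_t(t)\ge ct^{1+d}\qquad\text{and}\qquad N_t(\theta t)\ge\tfrac13\theta^\nu N_t(t)\ge\theta^dN_t(t).$$
We claim that for small $t$,
\begin{equation}\label{eq:ind2}
N_t(\theta^kt)\ge\theta^dN_t(\theta^{k-1}t)\quad\text{for all }k\ge1\text{ with }\theta^kt\ge t^\gamma.
\end{equation}
Suppose that this fails for a sequence $t_i\to0$, for the first time at $k=k_i+1\ge2$. Put $\rho_i=\theta^{k_i-1}t_i$. The preceding cases give $N_{t_i}(\rho_i)\ge ct_i\rho_i^d\ge c\rho_i^{1+d}$. Consider
$$H_i(x)=\frac{w(X_{t_i}+T_{\rho_i}x)}{N_{t_i}(\rho_i)}=\frac{\rho_i}{N_{t_i}(\rho_i)}\big(D_{z_2}v_{t_i,\rho_i}-z_2\big).$$
Lemma~\ref{lem:compact} applies, by \eqref{eq:vt} and because $\rho_i^{1+\sigma}/N_{t_i}(\rho_i)\le C\rho_i^{\sigma-d}\to0$. A limit $H$ satisfies $|H|\le1$ in $\cB_1$, $H(0)=0$, and $\sup_{\cB_\theta}|H|\ge\theta^d$. By \eqref{eq:exp},
$$|H-b_0s^\nu\cos j\omega|\le C_0\|x\|.$$
We apply \eqref{eq:cone} to $e(\rho)=\sup_{\cB_\rho}|H|$. It shows that \eqref{eq:ind2} holds at $k_i+1$ for large $i$, and this contradiction proves the claim.

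Finally, let $\rho$ be the smallest number of the form $\theta^kt$ with $\rho\ge t^\gamma$. By \eqref{eq:ind2},
$$N_t(\rho)/\rho\ge ct\rho^{d-1}\ge ct^{1-\gamma(1-d)}\to\infty\quad\text{as }t\to0.$$
This contradicts \eqref{eq:upper}. Hence \eqref{eq:cont} is false, and the Hessian of $u$ is discontinuous at the origin.
\end{proof}

\begin{thebibliography}{JMSTX26}

\bibitem[And03]{And03} B. Andrews, \emph{Classification of limiting shapes for isotropic curve flows}, J. Amer. Math. Soc. \textbf{16} (2003), 443--459.

\bibitem[BCD17]{BCD17} S. Brendle, K. Choi, and P. Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. \textbf{219} (2017), 1--16.

\bibitem[Blo03]{Blo03} Z. B{\l}ocki, \emph{Interior regularity of the degenerate Monge--Amp\`ere equation}, Bull. Austral. Math. Soc. \textbf{68} (2003), 81--92.

\bibitem[Caf90a]{Caf90a} L. A. Caffarelli, \emph{A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity}, Ann. of Math. \textbf{131} (1990), 129--134.

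\bibitem[Caf90b]{Caf90b} L. A. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. \textbf{131} (1990), 135--150.

\bibitem[Caf91]{Caf91} L. A. Caffarelli, \emph{Some regularity properties of solutions of Monge Amp\`ere equation}, Comm. Pure Appl. Math. \textbf{44} (1991), 965--969.

\bibitem[Caf96]{Caf96} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials II}, Ann. of Math. \textbf{144} (1996), 453--496.

\bibitem[CG97]{CG97} L. A. Caffarelli and C. E. Guti\'errez, \emph{Properties of the solutions of the linearized Monge--Amp\`ere equation}, Amer. J. Math. \textbf{119} (1997), 423--465.

\bibitem[CT25]{CT25} T. C. Collins and F. Tong, \emph{Boundary regularity of optimal transport maps on convex domains}, arXiv preprint (2025).

\bibitem[DS09]{DS09} P. Daskalopoulos and O. Savin, \emph{On Monge--Amp\`ere equations with homogeneous right-hand sides}, Comm. Pure Appl. Math. \textbf{62} (2009), 639--676.

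\bibitem[Fig17]{Fig17} A. Figalli, \emph{The Monge--Amp\`ere equation and its applications}, European Mathematical Society, Z\"urich, 2017.

\bibitem[GN17]{GN17} P. Guan and L. Ni, \emph{Entropy and a convergence theorem for Gauss curvature flow in high dimension}, J. Eur. Math. Soc. \textbf{19} (2017), 3735--3761.

\bibitem[GTW99]{GTW99} P. Guan, N. S. Trudinger, and X.-J. Wang, \emph{On the Dirichlet problem for degenerate Monge--Amp\`ere equations}, Acta Math. \textbf{182} (1999), 87--104.

\bibitem[Gut16]{Gut16} C. E. Guti\'errez, \emph{The Monge--Amp\`ere equation}, second edition, Birkh\"auser, 2016.

\bibitem[JMSTX26]{JMSTX26} T. Jin, C. Mooney, A. Sen, X. Tu, and J. Xiong, \emph{Monotonicity, regularity and classification for the Monge--Amp\`ere obstacle problem}, arXiv:2611.29855.

\bibitem[JS26]{JS26} X. Jiang and Y. Shi, \emph{Sharp regularity in the degenerate Weyl problem}, arXiv:2612.34009.

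\bibitem[KLY23]{KLY23} T. Kim, K.-A. Lee, and H. Yun, \emph{Generalized Schauder theory and its application to degenerate/singular parabolic equations}, arXiv preprint (2023).

\bibitem[LS17]{LS17} N. Q. Le and O. Savin, \emph{Schauder estimates for degenerate Monge--Amp\`ere equations and smoothness of the eigenfunctions}, Invent. Math. \textbf{207} (2017), 389--423.

\bibitem[LS26]{LS26} S. Li and X. Su, \emph{On the degenerate Weyl problem on isometric immersions}, arXiv:2609.28905.

\bibitem[RSW08]{RSW08} C. Rios, E. T. Sawyer, and R. L. Wheeden, \emph{Regularity of subelliptic Monge--Amp\`ere equations}, Adv. Math. \textbf{217} (2008), 967--1026.

\bibitem[Sim83]{Sim83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem[Wan95]{Wan95} X.-J. Wang, \emph{Some counterexamples to the regularity of Monge--Amp\`ere equations}, Proc. Amer. Math. Soc. \textbf{123} (1995), 841--845.

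\end{thebibliography}

\end{document}
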